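\documentclass[reqno]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}{Corollary}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\numberwithin{lemma}{section}
\numberwithin{remark}{section}

\newcommand\R{\mathbb{R}}
\newcommand\cC{\mathcal{C}}
\newcommand\cJ{\mathcal{J}}
\newcommand\cK{\mathcal{K}}
\newcommand\cT{\mathcal{T}}
\newcommand\ww{\boldsymbol{w}}
\newcommand\ud{\,\mathrm{d}}
\DeclareMathOperator\supp{supp}

\title[Soliton resolution for scalar fields]{Soliton resolution for an explicit class of massive (1+1)-scalar field models}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider the equation
\[
\partial_t^2\phi-\partial_x^2\phi+W'(\phi)=0,\quad (t,x)\in\R\times\R,
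\]
for a nonnegative potential with nondegenerate vacua. We give an explicit condition on $W$ under which every finite energy solution decomposes, as $t\to\infty$, into finitely many kinks and free Klein--Gordon radiation. There is no assumption of smallness or symmetry, no spectral hypothesis and no Fermi golden rule. In particular, all kinks of these models are asymptotically stable, and there are no breathers or wobbling kinks of any size. The condition asks that $W$ be flat at the vacua and have a one-sided lack of smoothness next to them. Any smooth model can be made to satisfy it by an explicit modification in arbitrarily small neighborhoods of its vacua.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{General setting}
We are interested in the large time behavior of arbitrary finite energy solutions of
\begin{equation}\label{eq:W}
\partial_t^2\phi-\partial_x^2\phi+W'(\phi)=0,\quad (t,x)\in\R\times\R.
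\end{equation}
Throughout the paper,
\begin{equation}\label{on:W}
\begin{cases}
W:\R\to[0,\infty)\text{ is }\cC^3,\quad \int_{-\infty}^0\sqrt W=\int_0^\infty\sqrt W=\infty,\\
Z=W^{-1}(0)\text{ is not empty, and }W''(\zeta)>0\text{ for all }\zeta\in Z.
\end{cases}
\end{equation}
The points $\zeta$ of the discrete set $Z$ are the \emph{vacua}, and $m_\zeta=\sqrt{W''(\zeta)}$ is the mass of $\zeta$. The energy and the momentum are
\[
E=\int\Big(\tfrac12\phi_t^2+\tfrac12\phi_x^2+W(\phi)\Big)\ud x,\qquad P=\int\phi_t\phi_x\ud x .
\]
It is classical that data of finite energy generate a unique global solution, with $(\phi(t)-\phi(0),\phi_t(t))$ continuous in $H^1\times L^2$. The quantities $E$ and $P$ and the vacua $\phi(t,\pm\infty)$ are conserved. The word \emph{solution} always refers to this class, which is invariant under Lorentz transformations.

A nonconstant static solution $H$ is strictly monotone and joins two consecutive vacua. We call it a \emph{kink}, whether it increases or decreases. For $|c|<1$ and $\gamma=(1-c^2)^{-1/2}$, the function $H(\gamma(x-ct))$ is a \emph{moving kink of speed $c$}. A \emph{free wave of mass $m$} is a solution of $\Box v+m^2v=0$ with data in $H^1\times L^2$, where $\Box=\partial_t^2-\partial_x^2$.

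Kowalczyk, Martel, Mu\~noz and Van Den Bosch \cite{KMMV} found an explicit condition on $W$ under which a kink attracts all nearby solutions, locally in space. This is the local part of the soliton resolution conjecture, according to which, for a typical non-integrable potential, every solution splits into kinks and radiation. Some condition on $W$ is necessary, as the breathers and wobbling kinks of the sine-Gordon equation show. Our purpose is to give an explicit sufficient condition for the global statement.

\subsection{Main results}
The first hypothesis is that the nonlinearity is flat at the vacua:
\begin{equation}\label{on:flat}
W''(\zeta+u)=m_\zeta^2+O(|u|^M)\ \text{ as }u\to0,\quad\text{for all }\zeta\in Z\text{ and all }M\geq1.
\end{equation}
Recall that a continuous function is \emph{locally semiconvex} if its second distributional derivative is locally bounded below. It then has one-sided derivatives everywhere, and we call \emph{corner} a point where they differ. The second hypothesis is that, for some odd integer $p\geq3$,
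\begin{equation}\label{on:rough}
\begin{cases}
W\text{ is }\cC^p\text{ and }W^{(p)}\text{ is locally semiconvex,}\\
\text{every vacuum is an endpoint of a nonempty open interval}\\
\quad\text{in which the corners of }W^{(p)}\text{ are dense.}
\end{cases}
\end{equation}
Both hypotheses hold if $W$ is smooth outside small neighborhoods of the vacua and is given by $W(\zeta+u)=\frac12m_\zeta^2u^2+V(u)$ on slightly larger ones, where
\begin{equation}\label{def:V}
V(u)=\sum_{n=1}^\infty2^{-n}\sum_{k=1}^n\Big(u-\frac kn\Big)_+^{p+1}.
\end{equation}

\begin{theorem}[Soliton resolution]\label{th:1}
Assume \eqref{on:W}, \eqref{on:flat} and \eqref{on:rough}. Let $\phi$ be any finite energy solution of \eqref{eq:W}. There exist an integer $n\geq0$, vacua $\zeta_0,\dots,\zeta_n$, kinks $H_j$ with $H_j(-\infty)=\zeta_{j-1}$ and $H_j(+\infty)=\zeta_j$, speeds $-1<c_1\leq\dots\leq c_n<1$, functions $y_1,\dots,y_n$ of class $\cC^1$, and free waves $v_0,\dots,v_n$ of masses $m_{\zeta_0},\dots,m_{\zeta_n}$, such that the following hold as $t\to+\infty$. We write $\gamma_j=(1-c_j^2)^{-1/2}$.
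\begin{enumerate}
\item Uniform decomposition. We have $\dot y_j\to c_j$, $y_{j+1}-y_j\to\infty$ and
\[
\sup_{x\in\R}\Big|\phi(t,x)-\zeta_0-\sum_{j=1}^n\big[H_j(\gamma_j(x-y_j(t)))-\zeta_{j-1}\big]\Big|\to0.
\]
\item Convergence near the kinks. For all $j$ and all $R>0$,
\[
(\phi,\phi_t)(t,\cdot+y_j(t))\to\big(H_j(\gamma_j\,\cdot),-c_j\gamma_jH_j'(\gamma_j\,\cdot)\big)\quad\text{in }(H^1\times L^2)(-R,R).
\]
\item Scattering between the kinks. Set $c_0=-\infty$ and $c_{n+1}=+\infty$. For $0\leq j\leq n$ and every closed interval $J\subset(c_j,c_{j+1})$, the function $r=\phi-\zeta_j-v_j$ satisfies
\[
\int_{x/t\in J}\big(r_t^2+r_x^2+r^2\big)(t,x)\ud x\to0.
\]
\end{enumerate}
\end{theorem}

The heart of the proof is a classification of the solutions that emit no radiation.

\begin{definition}\label{def:NR}
A solution $\phi$ is \emph{non-radiative with speed $c\in\R$} if, for every $\eta>0$,
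\[
\lim_{t\to\pm\infty}\int_{|x-ct|>\eta|t|}\Big(\tfrac12\phi_t^2+\tfrac12\phi_x^2+W(\phi)\Big)\ud x=0 .
\]
\end{definition}

\begin{theorem}[Rigidity]\label{th:2}
Assume \eqref{on:W}, \eqref{on:flat} and \eqref{on:rough}. A non-radiative solution with speed $c$ is a vacuum or a moving kink of speed $c$.
\end{theorem}

Periodic and almost periodic solutions are non-radiative. Theorem~\ref{th:2} therefore rules out breathers and wobbling kinks of any amplitude and any period. From Theorem~\ref{th:1}, we deduce in \S\ref{S:5.2} that every kink is asymptotically stable in the sense of \cite{KMMV}. In a double-well model, the kink attracts all solutions of its topological class whose energy is less than that of three kinks.

Away from the vacua, the hypotheses allow any smooth positive function. The linearized operator around a kink can thus have any number of internal modes. Threshold resonances play no role, and no Fermi golden rule has to be checked. In \S\ref{S:5.1}, we write down admissible potentials that agree with a given smooth model, such as $\phi^4$, $\phi^6$ or sine-Gordon, outside arbitrarily small neighborhoods of the vacua.

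\begin{remark}
We point out what is not proved. Condition \eqref{on:rough} allows any finite degree of smoothness but excludes $\cC^\infty$ potentials. In particular, the conjecture for the unmodified $\phi^4$ model is not settled here. Also, in a region of width $o(t)$ around a kink, the remainder is shown to vanish uniformly and in the local energy norm, but we do not claim that its total energy there tends to zero.
\end{remark}

\subsection{References}
The decomposition into kinks and dispersive waves was observed numerically by Komech, Mauser and Vinnichenko \cite{KMV}. For the sine-Gordon equation, large time asymptotics follow from inverse scattering \cite{CLL}. Without integrability, soliton resolution is known for radial energy-critical waves and equivariant wave maps (see \cite{DKM,JL2}), and for the Klein--Gordon equation on the line with damping \cite{CMY}. To our knowledge, the literature contains no example of an undamped, non-integrable model \eqref{eq:W} with massive vacua and kinks for which it has been proved.

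The closest earlier results are perturbative. Asymptotic stability in the energy space was proved in \cite{KMM} for odd perturbations of the $\phi^4$ kink, and in \cite{KMMV} without symmetry, under a condition that excludes internal modes and resonances. Internal modes are treated, under a Fermi golden rule, in \cite{KM1,CM} for odd data and by Chen, Li and Yang \cite{CLY} for moving kinks. The last paper also reports work of Kowalczyk and Martel on several modes. For weighted data we refer to \cite{KK,LS,CL,CDKP}, and for resonances in the energy space to \cite{PP}. Flatness of finite order at the vacua is assumed by Kopylova and Komech \cite{KK}. Multi-kinks without radiation are studied in \cite{CJ,JKL,JL1}. Results on breathers mostly concern small amplitudes or perturbations of the sine-Gordon equation \cite{SK,De,BMW,GGSZ,KM2}.

Several ideas used below come from earlier work. The reduction of an asymptotic statement to a Liouville theorem follows Martel and Merle \cite{MM}; see also \cite{KoKo,Ta}. The term non-radiative is taken from Duyckaerts, Kenig and Merle \cite{DKM}. Viewing \eqref{eq:W} as an evolution in $x$, and using that time frequencies above the mass cannot stay localized, are classical in the study of breathers \cite{Co,GGSZ} and in \cite{KoKo}. The function $\Phi$ of \S\ref{S:2.2} is the Airy stress function of elasticity, and the role of its convexity is suggested by Serre's divergence-free positive tensors \cite{Se}. The principle that a singular source must radiate is familiar from scattering by corners \cite{BPS}. Singularities of the nonlinearity, in the complex domain, also enter \cite{De,BMW}. Finally, \S\ref{S:4.2} uses a propagation estimate of the type introduced by Graf \cite{Gr}.

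\section{Limit profiles}\label{S:2}
In this section we assume only \eqref{on:W}. We prove that all the profiles that a solution displays at large time are non-radiative.

\subsection{Preliminary observations}\label{S:2.1}
We write $F=W'$ and $z=(t,x)$. Constants may depend on $W$ and on the solution. We fix a smooth even function $\chi:\R\to[0,1]$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. Set
\begin{gather*}
e=\tfrac12(\phi_t^2+\phi_x^2)+W(\phi),\qquad q=\phi_t\phi_x,\\
\sigma=\tfrac12(\phi_t^2+\phi_x^2)-W(\phi),\qquad \ell=\tfrac12(\phi_t^2-\phi_x^2)-W(\phi).
\end{gather*}
The local conservation laws are $e_t=q_x$ and $q_t=\sigma_x$. Since $|q|\leq e$, energy propagates with speed at most $1$. We also recall d'Alembert's formula
\begin{equation}\label{eq:dAl}
(\phi_t\pm\phi_x)(t,x)=(\phi_t\pm\phi_x)(0,x\pm t)-\int_0^tF\big(\phi(s,x\pm(t-s))\big)\ud s .
\end{equation}

From $|\phi_x|\sqrt{2W(\phi)}\leq e$ and \eqref{on:W}, a solution is bounded on $\R^2$. For the same reason, if the energy of $\phi(t)$ in an interval of length at least $1$ is a small number $\mu$, then $|\phi(t)-\zeta|\leq C\sqrt\mu$ on this interval for some $\zeta\in Z$. As $\phi_t$ and $\phi_x$ are bounded in $L^2$,
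\begin{equation}\label{eq:Holder}
|\phi(z)-\phi(z')|\leq C|z-z'|^{1/2}.
\end{equation}
Last, if $v\in\cC(\R,L^2)$ solves $\Box v+m^2v=0$ and $L\geq1/m$, then
\begin{equation}\label{eq:mean}
\sup_{t\in\R}\|v(t)\|_{L^2}^2\leq\frac2L\int_{-L}^L\|v(t)\|_{L^2}^2\ud t .
\end{equation}
Indeed, $\hat v=A\cos\omega t+B\sin\omega t$ with $\omega\geq m$, and the mean of $|\hat v|^2$ over $[-L,L]$ is at least $\frac14(|A|^2+|B|^2)$.

\subsection{The stress function}\label{S:2.2}
By the conservation laws, there is a unique $\Phi\in\cC^1(\R^2)$ with $\Phi(0)=0$, $\Phi_x=\int_{-\infty}^xe$ and $\Phi_t=\int_{-\infty}^xq$. It satisfies
\[
|\Phi_x|\leq E,\quad|\Phi_t|\leq E,\qquad\Phi_{xx}=e,\quad\Phi_{tx}=q,\quad\Phi_{tt}=\sigma .
\]
In particular, $\Phi$ is convex in $x$, and
\begin{equation}\label{eq:tent}
\Phi(t,x_0+R)+\Phi(t,x_0-R)-2\Phi(t,x_0)=\int(R-|x-x_0|)_+\,e(t,x)\ud x.
\end{equation}
For $c\in\R$, $\zeta\in Z$ and $u=\phi-\zeta$, direct computations give
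\begin{gather}
\sigma+2cq+c^2e=(\phi_x+c\phi_t)^2+(1-c^2)\ell,\label{eq:dir}\\
\ell=\tfrac14\Box(u^2)+\tfrac12uF(\phi)-W(\phi).\label{eq:ell}
\end{gather}
The left side of \eqref{eq:dir} is $(\partial_t+c\partial_x)^2\Phi$. The next lemma says that $\Phi$ is also convex in timelike directions, up to a sublinear error. We fix
\[
\beta=\tfrac{12}{13}.
\]

\begin{lemma}[Almost convexity]\label{le:convex}
There is $C>0$ such that, for all $z\in\R^2$, all $\ww=(1,c)$ with $|c|\leq2$, all $L\geq1$ and all $s\in[0,L]$,
\[
\Phi(z+s\ww)\leq\Big(1-\frac sL\Big)\Phi(z)+\frac sL\,\Phi(z+L\ww)+CL^\beta .
\]
\end{lemma}

\begin{proof}
Set
\[
f(s,\xi)=\Phi(z+s\ww+(0,\xi))-\Big(1-\frac sL\Big)\Phi(z)-\frac sL\,\Phi(z+L\ww),\qquad D=\max_{[0,L]}f(\cdot,0).
\]
We may assume that $D$ is larger than any fixed constant. Define $r$ by $r^3=D/E^2$, and consider on $[0,L]\times\R$
\[
g(s,\xi)=f(s,\xi)-DL^{-2}s(L-s)-r^{-3}\xi^2 .
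\]
The maximum of $g$ is at least $\frac34D$. Moreover, $f\leq6E\min(s,L-s)+E|\xi|$, so that $g\leq6E\min(s,L-s)+\frac14D$. Hence the maximum is attained at a point $(s_0,\xi_0)$ with $r<s_0<L-r$. Let $z_0=(t_0,x_0)=z+s_0\ww+(0,\xi_0)$. The second difference of $g$ in $s$ is nonpositive at this point, which gives
\begin{equation}\label{eq:contact}
\Phi(z_0+r\ww)+\Phi(z_0-r\ww)-2\Phi(z_0)\leq-2DL^{-2}r^2 .
\end{equation}
The second difference in $\xi$ with step $10r$, together with \eqref{eq:tent}, shows that $\int_{|x-x_0|\leq5r}e(t_0,x)\ud x\leq40r^{-2}$. By finite speed of propagation, there is thus a vacuum $\zeta$ such that $u=\phi-\zeta$ satisfies
\begin{equation}\label{eq:box}
\int_{|x-x_0|\leq4r}(e+u^2)\ud x+\sup_{|x-x_0|\leq4r}u^2\leq Cr^{-2}\quad\text{for }|t-t_0|\leq r .
\end{equation}

Denote by a tilde the convolution in $x$ with an even nonnegative mollifier of width $\sqrt r$. Let $U=\widetilde{u^2}$. On the segment $\{z_0+s\ww:|s|\leq r\}$, \eqref{eq:tent} and \eqref{eq:box} give
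\[
|\tilde\Phi-\Phi|\leq Cr^{-\frac32},\qquad|\partial_x^kU|\leq Cr^{-\frac{5+k}2}\ \ (k\leq2),\qquad\widetilde{|u|^3}\leq Cr^{-\frac72}.
\]
We use \eqref{eq:ell}, the bound $|\frac12uF-W|\leq C|u|^3$, and the identity $\Box=\partial_{\ww}^2-2c\partial_{\ww}\partial_x-(1-c^2)\partial_x^2$, where $\partial_{\ww}=\partial_t+c\partial_x$. Integrating by parts in $s$, we get
\[
\Big|\int_{-r}^r(r-|s|)\,\tilde\ell(z_0+s\ww)\ud s\Big|\leq C\big(r^{-\frac52}+r\cdot r^{-3}+r^2\cdot r^{-\frac72}\big)\leq Cr^{-\frac32}.
\]
By \eqref{eq:dir}, $\partial_{\ww}^2\tilde\Phi\geq(1-c^2)\tilde\ell$. The left side of \eqref{eq:contact} is therefore at least $-Cr^{-3/2}$. We obtain $Dr^{7/2}\leq CL^2$, that is, $D^{13/6}\leq CL^2$.
\end{proof}

Let $\ww=\pm(1,c)$ with $|c|\leq2$. For $1\leq s\leq s'\leq2s$, the lemma gives
\begin{equation}\label{eq:slope}
\frac{\Phi(z+s\ww)-\Phi(z)}s\leq\frac{\Phi(z+s'\ww)-\Phi(z)}{s'}+Cs^{\beta-1}.
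\end{equation}
Summing over dyadic scales, we see that \eqref{eq:slope} holds for all $1\leq s\leq s'$. These slopes thus have a limit as $s\to\infty$, and it does not depend on $z$ since $\Phi$ is Lipschitz. In particular,
\begin{equation}\label{def:Theta}
\Theta(c)=\lim_{t\to+\infty}t^{-1}\Phi(t,ct)
\end{equation}
exists uniformly for $|c|\leq2$, and $\Theta$ is convex.

\subsection{Non-radiative solutions}

\begin{lemma}\label{le:NR}
Let $\phi$ be non-radiative with speed $c$.
\begin{enumerate}
\item If $|c|\geq1$, then $\phi$ is a vacuum.
\item If $|c|<1$, then $\phi(\gamma(t+cx),\gamma(x+ct))$ is non-radiative with speed $0$.
\item If $c=0$, then for all $t,s,x$,
\begin{equation}\label{eq:confined}
|\Phi(t+s,x)-\Phi(t,x)|\leq C(1+|s|)^\beta .
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
For any solution, the functions $\Phi_\lambda(z)=\lambda^{-1}\Phi(\lambda z)$ are uniformly Lipschitz. By finite speed of propagation, each of their limits as $\lambda\to\infty$ equals $0$ for $x<-|t|$ and $Pt+Ex$ for $x>|t|$. Definition~\ref{def:NR} means that $\partial_x\Phi_\lambda$ tends to $0$ for $x<ct$ and to $E$ for $x>ct$. By convexity in $x$, this is equivalent to
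\begin{equation}\label{eq:blowdown}
\Phi_\lambda(t,x)\to E\,(x-ct)_+ .
\end{equation}
In that case $P=-cE$. Since $|P|\leq E-\int W(\phi)$, we obtain (1).

The Hessian of $\Phi$ is $\ud\phi\otimes\ud\phi-\big(\frac12(\phi_t^2-\phi_x^2)+W(\phi)\big)(\ud t^2-\ud x^2)$, a Lorentz covariant expression. Hence the stress function of the boosted solution is the boost of $\Phi$, up to an affine function. This affine function is constant, by the behavior in the region $x<-|t|$. Now (2) follows from \eqref{eq:blowdown}.

If $c=0$, the limiting slopes in the directions $\pm(1,0)$ vanish, and \eqref{eq:slope} gives (3).
\end{proof}

\begin{proposition}\label{pr:1}
Let $\phi$ be a solution and let $z_i=(t_i,x_i)$ with $t_i\to+\infty$. Along a subsequence, $\phi_i=\phi(z_i+\cdot)$ converges locally uniformly to a solution $\psi$, and one of the following holds.
\begin{enumerate}
\item The solution $\psi$ is a vacuum.
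\item We have $x_i/t_i\to c\in(-1,1)$, $\psi$ is non-radiative with speed $c$, and $(\phi_i,\partial_t\phi_i)(0)\to(\psi,\psi_t)(0)$ in $H^1_{\rm loc}\times L^2_{\rm loc}$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{eq:Holder}, a subsequence converges locally uniformly to a function $\psi$. We may assume that the first derivatives at time $0$ converge weakly in $L^2$. Passing to the limit in \eqref{eq:dAl}, we see that $\psi$ is a solution. If $|x_i|\geq\frac32t_i$ for infinitely many $i$, then $\psi$ is a vacuum by finite speed of propagation. We may therefore assume that $\ww_i=(1,x_i/t_i)$ converges to $\ww=(1,c)$ with $|c|\leq\frac32$. We also assume that $\Phi(z_i+\cdot)-\Phi(z_i)$ converges locally uniformly to a function $\Psi$.

Fix $z$ and $s\geq1$. Letting $s'\to\infty$ in \eqref{eq:slope}, we find
\[
\Psi(z)-\Psi(z-s\ww)\leq s\Theta(c)+Cs^\beta .
\]
Next, we use \eqref{eq:slope} at the point $z_i+z$, in the direction $-\ww_i$, with $s'=t_i$:
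\[
\frac{\Phi(z_i+z-s\ww_i)-\Phi(z_i+z)}s\leq\frac{\Phi(z)-\Phi(z_i+z)}{t_i}+Cs^{\beta-1}.
\]
The first term on the right tends to $-\Theta(c)$. Combining the two bounds, we obtain
\begin{equation}\label{eq:affine}
|\Psi(z+s\ww)-\Psi(z)-s\Theta(c)|\leq C(1+|s|)^\beta\quad\text{for all }z\in\R^2,\ s\in\R.
\end{equation}

By \eqref{eq:dAl}, $(\partial_t\pm\partial_x)(\phi_i-\psi)=g_i^\pm(x\pm t)+o(1)$ locally uniformly, where $g_i^\pm\rightharpoonup0$ in $L^2$. Along a subsequence, $\frac14(g_i^\pm)^2$ converges vaguely to a finite measure $\mu^\pm$. It follows that, for every $t$,
\[
\mu_t:=\Psi_{xx}(t,\cdot)=e[\psi](t,x)\ud x+\mu^+(\cdot+t)+\mu^-(\cdot-t),
\]
where $e[\psi]$ is the energy density of $\psi$. The total mass of $\mu_t$ does not depend on $t$. By \eqref{eq:tent} and \eqref{eq:affine}, for $\eta>0$ and $|t|\geq1$,
\[
\int\Big(1-\frac{|x-ct|}{\eta|t|}\Big)_+\ud\mu_t=\int\Big(1-\frac{|x|}{\eta|t|}\Big)_+\ud\mu_0+O(\eta^{-1}|t|^{\beta-1}).
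\]
The right side tends to $\mu_0(\R)$, and so $\mu_t(\{|x-ct|>\eta|t|\})\to0$ as $t\to\pm\infty$. Thus $\psi$ is non-radiative with speed $c$. If $|c|\geq1$, it is a vacuum by Lemma~\ref{le:NR}. If $|c|<1$, we also get $\mu^\pm=0$, which is the strong convergence.
\end{proof}

\section{Rigidity}\label{S:3}
In this section we prove Theorem~\ref{th:2}. By Lemma~\ref{le:NR}, it suffices to consider a solution $\phi$ that is non-radiative with speed $0$, and to prove that it is static.

\subsection{Change of variables}
Let $\zeta=\phi(t,+\infty)$ and set
\[
m=m_\zeta,\qquad u=\phi-\zeta,\qquad N=F(\phi)-m^2u,
\]
so that $\Box u+m^2u=-N$. For $\eta\in(0,1]$, let $\Omega_{\eta,R}=\{x>\eta|t|+R\}$. By Definition~\ref{def:NR},
\begin{equation}\label{eq:exterior}
\lim_{R\to\infty}\ \sup_{t\in\R}\int_{\eta|t|+R}^\infty e\ud x=0,\quad\text{and so}\quad\lim_{R\to\infty}\ \sup_{\Omega_{\eta,R}}|u|=0 .
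\end{equation}
From \S\ref{S:3.4} on, we use the null coordinates
\[
a=\tfrac12(x+t),\qquad b=\tfrac12(x-t),
\]
in which the equation reads $\phi_{ab}=F(\phi)$. Time reversal exchanges $a$ and $b$.

\subsection{Heuristic}
Differentiating $p+1$ times in $a$ and integrating along a light ray, we find formally
\[
\Big[\partial_a^{p+2}\phi\Big]_{b=-\infty}^{b=+\infty}=\int F^{(p+1)}(\phi)\,\phi_a^{p+1}\ud b+\text{lower order terms}.
\]
The left side is bounded, because the solution neither sends nor receives high frequency waves. A corner at the level $s$ contributes $\sum\phi_a^{p+1}/|\phi_b|$ to the right side, the sum being taken over the points of the ray where $\phi=s$. By semiconvexity, and since $p+1$ is even, all these contributions have the same sign. No light ray can therefore be tangent to a regular part of the level set $\{\phi=s\}$.

Such levels are dense next to $\zeta$, and this prevents the tail of the solution from oscillating. A tail of constant sign is, to leading order, a positive superposition of real exponentials. Only the static exponential is compatible with \eqref{eq:exterior}.

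The proof follows these three steps: smoothness of the far field (Proposition~\ref{pr:2}), absence of tangency (Proposition~\ref{pr:3}), and classification of the tail (\S\S\ref{S:3.5}--\ref{S:3.6}).

\subsection{First key estimate}

\begin{lemma}\label{le:decay}
For all $\eta\in(0,1]$ and $M\geq1$, we have $|N(t,x)|\leq C_{\eta,M}\,x^{-M}$ for $x\geq\max(1,\eta|t|)$.
\end{lemma}

\begin{proof}
Let $\delta>0$ be small and $L=\delta^{-104}$. We claim that
\begin{equation}\label{eq:half}
|u|\leq\delta\text{ on }z_0+[-2L,2L]^2\quad\Longrightarrow\quad|u(z_0)|\leq\tfrac12\delta .
\end{equation}
The constants below do not depend on $z_0$, and we translate $z_0$ to $0$. By \eqref{on:flat}, $|N|+|\frac12uF-W|\leq CL^{-2}$ on the square. We multiply the identity
\[
\Phi_{tt}=u_x^2+\tfrac14\Box(u^2)+\tfrac12uF-W
\]
by $\chi(t/L)\chi(x/L)$ and integrate by parts. On the left, $\Phi(t,x)$ can be replaced by $\Phi(t,x)-\Phi(0,x)$. Using \eqref{eq:confined} and $\int_{|x|\leq2L}u^2\ud x\leq C$, we get
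\[
\iint_{[-L,L]^2}u_x^2\leq CL^\beta .
\]
Hence $w=\chi(2x/L)u$ satisfies
\[
\frac1L\int_{-L}^L\|w_x\|_{L^2}^2\ud t\leq CL^{-\frac1{13}},\qquad\int_{-L}^L\|\Box w+m^2w\|_{L^2}\ud t\leq CL^{-\frac1{26}}.
\]
Let $v$ be the free wave with the same data as $w$ at $t=0$. By the energy inequality, $\|v_x-w_x\|_{L^2}\leq CL^{-1/26}$ for $|t|\leq L$. Applying \eqref{eq:mean} to $v_x$, we find $\|w_x(0)\|_{L^2}\leq CL^{-1/26}$. Thus
\[
|u(0)|^2\leq\|w(0)\|_{L^2}\|w_x(0)\|_{L^2}\leq C\delta^4,
\]
which proves \eqref{eq:half} for $\delta\leq\delta_0$.

By \eqref{eq:exterior}, $|u|\leq\delta_0$ on some $\Omega_{\eta/2,R_0}$. Let $\delta_j=2^{-j}\delta_0$ and $R_{j+1}=R_j+4\delta_j^{-104}$. By \eqref{eq:half} and induction, $|u|\leq\delta_j$ on $\Omega_{\eta/2,R_j}$. Therefore $|u|\leq C_\eta x^{-1/104}$ for $x\geq\max(1,\eta|t|)$, and we conclude by \eqref{on:flat}.
\end{proof}

\begin{proposition}\label{pr:2}
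For every $M\geq1$, there is $C>0$ with the following property. If $x_0\geq C$ and $|t_0|\leq2x_0$, then there is a smooth function $U$ on $B=(t_0,x_0)+[-1,1]^2$ such that
\[
\|U\|_{\cC^{p+2}(B)}\leq C,\qquad\sup_B|\phi-U|\leq Cx_0^{-M}.
\]
\end{proposition}

\begin{proof}
By \eqref{eq:dAl}, $u_x(\cdot,x)$ depends continuously on $x$ in $L^2_{\rm loc}(\R)$. Since $u_x^2\leq2\Phi_{tt}+2W(\phi)$,
\begin{equation}\label{eq:trace}
\sup_{t,x}\int_t^{t+1}u_x^2(t',x)\ud t'\leq C.
\end{equation}
Let $k^2=\omega^2-m^2$. For $\theta\in\cC_c^\infty(\R)$, denote by $C^\theta_y$ and $S^\theta_y$ the Fourier multipliers in the variable $t$ with symbols $\theta(\omega)\cos(ky)$ and $\theta(\omega)\sin(ky)/k$. They are convolutions with Schwartz functions. The equation reads $u_{xx}=u_{tt}+m^2u+N$, and Duhamel's formula in $x$ gives, for all $x$ and $x'$,
\begin{equation}\label{eq:side}
\theta(D_t)u(\cdot,x)=C^\theta_{x-x'}u(\cdot,x')+S^\theta_{x-x'}u_x(\cdot,x')+\int_{x'}^xS^\theta_{x-y}N(\cdot,y)\ud y .
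\end{equation}
Set $\Lambda=x_0^{2M}$, $\theta_0=\chi(\omega/2m)$ and $\theta_1=\chi(\omega/\Lambda)-\theta_0$. Note that $|t|\leq3x$ on $B$.

\emph{High frequencies.} By \eqref{eq:Holder}, $|u-\chi(D_t/\Lambda)u|\leq C\Lambda^{-1/2}=Cx_0^{-M}$.

\emph{Low frequencies.} We use \eqref{eq:side} with $\theta=\theta_0$ and $x'=x_0$, and define $U-\zeta$ as the sum of the first two terms on the right. By \eqref{eq:trace}, each derivative of $U$ is bounded on $B$, uniformly in $(t_0,x_0)$. The integral term is $O(x_0^{-M})$ on $B$. Indeed, $N(t',y)=O(x_0^{-M})$ for $|t'|\leq6y$, $N$ is bounded, and the kernel decays rapidly.

\emph{Intermediate frequencies.} It remains to prove that $|\theta_1(D_t)u|\leq Cx_0^{-M}$ on $B$. On the support of $\theta_1$, $k$ is real, $|k'|\leq2/\sqrt3$, and the higher derivatives of $k$ are bounded. The kernel $\cK_y$ of $C_y^{\theta_1}$ or $S_y^{\theta_1}$ therefore satisfies
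\[
\|\cK_y\|_{L^2}^2+\|\cK_y\|_{L^\infty}\leq C\Lambda,\qquad|\cK_y(\tau)|\leq C_j\Lambda|\tau|^{-j}\quad\text{for }|\tau|\geq2|y|\text{ and all }j,
\]
the last bound coming from integrations by parts in $\omega$.

Let $(t,x)\in B$ and $y\geq x$. If $|t'|>6y$, then $|t-t'|\geq|t'|/2\geq2|x-y|$. Splitting the convolution at $|t'|=6y$ and using Lemma~\ref{le:decay}, we get
\[
|S^{\theta_1}_{x-y}N(\cdot,y)(t)|\leq C_j\Lambda y^{1-j}.
\]
For $j$ large, the integral term in \eqref{eq:side} is thus $O(x_0^{-M})$, uniformly in $x'\geq x$. By the same splitting and \eqref{eq:trace}, the other two terms are bounded by
\[
C\Lambda^{1/2}\Big(\int_{|t'|\leq6x'}e(t',x')\ud t'\Big)^{1/2}+\frac{C\Lambda}{x'}.
\]
The mean of the last integral over $x'\in[X,2X]$ is at most $24\sup_{|t'|\leq12X}\int_X^\infty e$. By \eqref{eq:exterior}, this tends to $0$ as $X\to\infty$. We conclude by letting $x'\to\infty$ along a suitable sequence.
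\end{proof}

By reflection in $x$, the same statement holds for $x_0\leq-C$ and $|t_0|\leq2|x_0|$.

\subsection{Second key estimate}\label{S:3.4}
From now on, $\phi$ is written as a function of $(a,b)$.

\begin{proposition}\label{pr:3}
The solution $\phi$ is of class $\cC^2$. At any point where the value of $\phi$ is a corner of $W^{(p)}$, we have $\phi_a=0$ if and only if $\phi_b=0$.
\end{proposition}

\begin{proof}
Multiplying $F$ by a smooth nonnegative cut-off equal to $1$ near the range of $\phi$, we may assume that $F,\dots,F^{(p)}$ are bounded and that $F^{(p+1)}\geq-C$ as a measure. Let $h>0$ be small and
\[
R=h^{-\frac1{4(p+2)}}.
\]
Let $\rho_h\geq0$ be a mollifier supported in $[-h^{p+2},h^{p+2}]$, and $F_h=F*\rho_h$. Then
\[
|F_h-F|\leq Ch^{p+2},\qquad|F_h^{(j)}|\leq C\ \ (j\leq p),\qquad F_h^{(p+1)}\geq-C .
\]

\emph{Step 1. Approximation on a thin strip.} Let $a_0$ lie in a fixed bounded set, and let $\Sigma=\{|a-a_0|\leq h,\ |b|\leq R\}$. We apply Proposition~\ref{pr:2} at both ends of $\Sigma$, with $M=4(p+2)^2$. It gives smooth functions $U_\pm$ on $[a_0-h,a_0+h]$ such that
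\[
\|U_\pm\|_{\cC^{p+2}}\leq C,\qquad|\phi(a,\pm R)-U_\pm(a)|\leq Ch^{p+2}.
\]
Define $\psi$ on $\Sigma$ by
\begin{equation}\label{def:psi}
\psi_a(a,b)=U_-'(a)+\int_{-R}^bF_h(\psi(a,b'))\ud b',\qquad\psi(a_0,b)=\phi(a_0,b).
\end{equation}
This is an ordinary differential equation in $\cC([-R,R])$ with a smooth, globally Lipschitz right side. Thus $\psi$ exists and is smooth in $a$. On the other hand,
\[
\phi(a,b)=\phi(a_0,b)+\phi(a,-R)-\phi(a_0,-R)+\int_{a_0}^a\int_{-R}^bF(\phi).
\]
Subtracting, we find $\sup_\Sigma|\psi-\phi|\leq Ch^{p+2}+ChR\sup_\Sigma|\psi-\phi|$. As $hR$ is small,
\begin{equation}\label{eq:close}
\sup_\Sigma|\psi-\phi|\leq Ch^{p+2}.
\end{equation}
Differentiating \eqref{def:psi} at most $p$ times, we obtain by induction
\begin{equation}\label{eq:der}
|\partial_a^j\psi|\leq CR^j\quad\text{on }\Sigma,\text{ for }1\leq j\leq p+1 .
\end{equation}

\emph{Step 2. Regularity.} By \eqref{eq:close} and \eqref{eq:der}, the third differences of $\phi(\cdot,0)$ with step $h/3$ are $O(h^3R^3)=O(h^{5/2})$, locally uniformly. The characterization of H\"older spaces by finite differences \cite[Chapter~2]{DL} shows that $\phi(\cdot,0)$ is locally $\cC^{2,1/2}$. By time reversal, so is $\phi(0,\cdot)$. The formula
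\[
\phi(a,b)=\phi(a,0)+\phi(0,b)-\phi(0,0)+\int_0^a\int_0^bF(\phi)
\]
now shows that $\phi$ is $\cC^1$, and then that it is $\cC^2$.

\emph{Step 3. Upper bound.} Let $s$ be a corner of $W^{(p)}=F^{(p-1)}$. For some $\mu>0$, we have $F^{(p+1)}\geq\mu\delta_s-C$, and so $F_h^{(p+1)}\geq\mu\rho_h(\cdot-s)-C$. By the chain rule and \eqref{eq:der},
\[
\partial_a^{p+1}\big[F_h(\psi)\big]=F_h^{(p+1)}(\psi)\,\psi_a^{p+1}+O(R^{p+1}).
\]
Since $p+1$ is even, \eqref{def:psi} gives
\[
\partial_a^{p+2}\psi(a,R)\geq\mu\int_{-R}^R\rho_h(\psi-s)\,\psi_a^{p+1}\ud b-CR^{p+2}.
\]
We multiply by $\chi(2(a-a_0)/h)$ and integrate in $a$. On the left, we write $\psi(\cdot,R)=U_++O(h^{p+2})$ and integrate the error by parts $p+2$ times. The left side is then $O(h)$, and therefore
\begin{equation}\label{eq:sum}
\int_{-R}^R\int_{|a-a_0|\leq h/2}\rho_h(\psi-s)\,\psi_a^{p+1}\ud a\ud b\leq ChR^{p+2}=Ch^{3/4}.
\end{equation}

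\emph{Step 4. Lower bound at a tangency.} Suppose that $\phi=s$, $\phi_b=0$ and $|\phi_a|=\kappa>0$ at a point $(a_0,b_0)$. As $\phi$ is $\cC^2$, there is $\varepsilon>0$ such that
\[
|\psi(a_0,b)-s|=|\phi(a_0,b)-s|\leq\kappa h/8\quad\text{for }|b-b_0|\leq\varepsilon\sqrt h .
\]
For such $b$ and $|a-a_0|\leq h$, \eqref{eq:close} and \eqref{eq:der} give, as $h\to0$,
\[
\psi_a(a,b)=\frac{\phi(a_0+h,b)-\phi(a_0,b)}h+O(hR^2)=\phi_a(a_0,b_0)+o(1).
\]
Hence $|\psi_a|\geq\kappa/2$. As $a$ runs over $[a_0-h/2,a_0+h/2]$, the function $\psi(a,b)-s$ is monotone and covers $[-\kappa h/8,\kappa h/8]$, which contains the support of $\rho_h$. The inner integral in \eqref{eq:sum} is thus at least $(\kappa/2)^p$ for these values of $b$, and it is nonnegative for all the others. We obtain $h^{1/2}\leq Ch^{3/4}$, which is false for small $h$.

This proves that $\phi_b=0$ implies $\phi_a=0$. The converse follows by time reversal.
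\end{proof}

\subsection{Sign of the tail}\label{S:3.5}
Semiconvexity is not used any more. Replacing $(\phi,W)$ by $(-\phi,W(-\,\cdot))$ if necessary, we may thus assume that the corners are dense in $(\zeta,\zeta+\delta)$ for some $\delta>0$. Rescaling $(t,x)$, we assume $m=1$. We decrease $\delta$ so that
\begin{equation}\label{eq:Fprime}
\tfrac12\leq F'\leq2\quad\text{on }[\zeta-\delta,\zeta+\delta].
\end{equation}
For $z=(a_0,b_0)$, let $Q_z=\{a\geq a_0,\ b\geq b_0\}$. By \eqref{eq:exterior}, $u$ tends to $0$ at infinity in every such quadrant.

\begin{lemma}\label{le:nomax}
The restriction of $u$ to a light ray has no local maximum with value in $(0,\delta)$.
\end{lemma}

\begin{proof}
By time reversal, it suffices to consider a local maximum of $u(a_0,\cdot)$ at a point $b_0$. Where $0<u<\delta$, we have $\partial_a\phi_b=F(\phi)>0$. By the implicit function theorem, the set $\{\phi_b=0\}$ is near $(a_0,b_0)$ a $\cC^1$ graph $a=\alpha(b)$, and
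\[
\alpha'(b_0)=-\phi_{bb}/F(\phi)\geq0 .
\]
We continue this graph to a maximal interval $[b_0,b_1)$ on which $0<u<\delta$.

The derivative of $\phi$ along the graph is $\phi_a\alpha'$. If it were nonzero somewhere, $\phi$ would take a corner value at a nearby point of the graph where $\phi_a\neq0$. This is excluded by Proposition~\ref{pr:3}. Hence $\phi_a\alpha'=0$, and $\phi$ is equal to a constant $s\in(\zeta,\zeta+\delta)$ on the graph.

On the relatively open set $\{\alpha'\neq0\}$ we have $\phi_a=0$, and by differentiation $\phi_{aa}\alpha'=-F(s)\neq0$. This identity extends to the closure, so that the set is also closed in $[b_0,b_1)$. Thus $\alpha'$ vanishes either everywhere or nowhere, and in both cases $\alpha$ is nondecreasing. The graph therefore stays in $Q_{(a_0,b_0)}$. It is bounded, since $u$ tends to $0$ at infinity in this quadrant. But then it has a limit point as $b\to b_1$, and the implicit function theorem continues it beyond $b_1$. This is a contradiction.
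\end{proof}

For $0<\eta\leq\frac12$, choose $R_\eta$ such that $|u|<\delta$ on $\Omega_\eta:=\Omega_{\eta,R_\eta}$, and let $\Omega=\bigcup_\eta\Omega_\eta$. Note that $Q_z\subset\Omega_\eta$ whenever $z\in\Omega_\eta$. Define
\[
Kf(z)=\iint_{Q_z}f\ud a\ud b .
\]

\begin{lemma}\label{le:sign}
For every $z\in\Omega$, the function $u$ does not change sign on $Q_z$. Moreover,
\begin{equation}\label{eq:K}
u=K\,F(\phi)\quad\text{and}\quad|u|=K\,|F(\phi)|\quad\text{on }\Omega .
\end{equation}
\end{lemma}

\begin{proof}
Let $z\in\Omega$. If $u$ does not change sign on $Q_z$, then \eqref{eq:K} holds at $z$. To see this, integrate $u_{ab}=F(\phi)$ over a square with vertex $z$ and let its size tend to infinity. The values of $u$ at the other three vertices tend to $0$, and $F(\phi)$ has the sign of $u$.

Suppose that $u(z)\leq0$. By Lemma~\ref{le:nomax}, $u\leq0$ on the two sides of $Q_z$. Repeating the argument from the points of one side, we get $u\leq0$ on $Q_z$. In particular, if $u(z)=0$, then \eqref{eq:K} forces $u\equiv0$ on $Q_z$.

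Finally, suppose that $u(z)u(z')<0$ for some $z'\in Q_z$. The segment $[z,z']$ then contains a zero $z''$ of $u$, and $z'\in Q_{z''}$. This gives $u(z')=0$, a contradiction.
\end{proof}

\subsection{Conclusion of the proof of rigidity}\label{S:3.6}
We use Bernstein's theorem in two variables \cite[\S4.2]{Bo}: \emph{if $Y$ is smooth on $(0,\infty)^2$ and $(-\partial_a)^j(-\partial_b)^kY\geq0$ for all $j,k\geq0$, then $Y$ is the Laplace transform of a unique positive measure on $[0,\infty)^2$.}

\emph{Step 1. Exponential decay.} By \eqref{eq:K}, $|u|$ is nonincreasing in $a$ and in $b$ on $\Omega$. Keeping only a square of side $2$ in the integral and using \eqref{eq:Fprime}, we get $|u(a,b)|\geq2|u(a+2,b+2)|$. Hence $|u|\leq Ce^{-(x-\eta|t|)/6}$ on $\Omega_\eta$. By \eqref{on:flat}, the function $\tilde N=|F(\phi)|-|u|$ satisfies
\[
|\tilde N|\leq|N|\leq Cg_\eta\quad\text{on }\Omega_\eta,\qquad\text{where }g_\eta=e^{-4x}\cosh(4\eta t).
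\]
A direct computation gives
\begin{equation}\label{eq:Kg}
Kg_\eta=\frac{g_\eta}{16(1-\eta^2)}\leq\frac{g_\eta}{12}.
\end{equation}

\emph{Step 2. The linear part of the tail.} We have $|u|=K|u|+K\tilde N$, and so $K^n|u|=|u|-\sum_{j=1}^nK^j\tilde N$ for all $n$. By \eqref{eq:Kg}, $K^n|u|$ converges on $\Omega$ to a continuous function $Y$ such that
\begin{equation}\label{eq:Y}
Y\geq0,\qquad Y=KY,\qquad\big|Y-|u|\big|\leq Cg_\eta\ \text{ on }\Omega_\eta .
\end{equation}
For every $n\geq1$,
\[
Y(a,b)=K^nY(a,b)=\int_a^\infty\!\!\int_b^\infty\frac{(a'-a)^{n-1}(b'-b)^{n-1}}{(n-1)!^2}\,Y(a',b')\ud b'\ud a' .
\]
Thus $Y$ satisfies the hypothesis of Bernstein's theorem in the interior of each quadrant contained in $\Omega$. Any two such quadrants contain a third one. By uniqueness, a single positive measure $\mu$ on $[0,\infty)^2$ gives
\[
Y=\int e^{-\lambda_1a-\lambda_2b}\ud\mu=\int\exp\Big(-\frac{\lambda_1+\lambda_2}2\,x-\frac{\lambda_1-\lambda_2}2\,t\Big)\ud\mu\quad\text{on }\Omega .
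\]
By \eqref{eq:Y}, $Y$ is bounded on the curve $x=\eta|t|+R_\eta+1$. Letting $t\to\pm\infty$ and using Fatou's lemma, we find $|\lambda_1-\lambda_2|\leq\eta(\lambda_1+\lambda_2)$ $\mu$-almost everywhere. Since $\eta$ is arbitrary, $\mu$ is carried by the diagonal. Therefore $Y$ depends only on $x$.

\emph{Step 3. The solution is static.} Fix $\tau\in\R$. Let $\phi^\tau$ be the translate of $\phi$ by $\tau$ in time, and $d=\phi^\tau-\phi$. Let $\Omega'=\{x>\frac12|t|+R_{1/2}+|\tau|\}$. If $(t,x)\in\Omega'$, the points $(t,x)$ and $(t+\tau,x)$ belong to the quadrant with vertex $(t,x-|\tau|)\in\Omega_{1/2}$, on which $u$ does not change sign. By \eqref{eq:Y} and Step 2, $|d|\leq Cg_{1/2}$ on $\Omega'$. On the other hand, $|d|\leq2K|d|$ on $\Omega'$, by \eqref{eq:K} and \eqref{eq:Fprime}. Iterating and using \eqref{eq:Kg}, we get $|d|\leq C6^{-n}g_{1/2}$ for all $n$. So $d=0$ on $\Omega'$.

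Now let $z$ be any point of $\R^2$. The set $Q_z\setminus\Omega'$ is bounded, and $|d_{ab}|\leq C|d|$. Hence $|d|\leq CK|d|$ on $Q_z$, and iterating this Volterra inequality gives $d(z)=0$. We have shown that $\phi$ is static, so that it is a vacuum or a kink. Theorem~\ref{th:2} is proved. \qed

\section{Soliton resolution}\label{S:4}
We now prove Theorem~\ref{th:1}. Let $\phi$ be an arbitrary solution.

\subsection{The kinks}\label{S:4.1}
Let $\Xi$ be the set of midpoints of pairs of consecutive vacua. The range of a kink contains exactly one point of $\Xi$, and we normalize kinks by $H(0)\in\Xi$. The set $X(t)=\{x:\phi(t,x)\in\Xi\}$ is compact, possibly empty.

Let $t_i\to\infty$ and $x_i\in X(t_i)$. The limit in Proposition~\ref{pr:1} is then not a vacuum. By Theorem~\ref{th:2}, along a subsequence,
\begin{equation}\label{eq:profile}
x_i/t_i\to c\in(-1,1),\qquad\phi(t_i+s,x_i+x)\to H(\gamma(x-cs)),
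\end{equation}
for a normalized kink $H$. The convergence is locally uniform in $(s,x)$, and holds in $H^1_{\rm loc}\times L^2_{\rm loc}$ at $s=0$. As $H$ is strictly monotone, an argument by contradiction gives the following. For all $R\geq2$ and $\varepsilon>0$, if $t$ is large enough, $x\in X(t)$ and $|s|\leq1$, then $X(t+s)\cap[x-R,x+R]$ is not empty and lies within $\varepsilon$ of $x+sx/t$.

For large $t$, the set $X(t)$ therefore consists of finitely many groups, whose diameters tend to $0$ and whose mutual distances tend to infinity. Moreover, the groups at times $t$ and $t+s$ correspond one-to-one, in order, for $|s|\leq1$. Their number $n$ is thus eventually constant. The kink $H_j$ attached to the $j$-th group by \eqref{eq:profile} is determined by the level crossed and the direction of the crossing, so it is eventually constant as well. Between two groups, and beyond the extreme ones, $\phi(t)$ stays in one component of $\R\setminus\Xi$. This component contains exactly one vacuum, which defines $\zeta_0,\dots,\zeta_n$. The kink $H_j$ joins $\zeta_{j-1}$ to $\zeta_j$.

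Let $\xi_j(t)$ be the smallest point of the $j$-th group. Then
\begin{equation}\label{eq:incr}
\sup_{|s|\leq1}\big|\xi_j(t+s)-\xi_j(t)-s\,\xi_j(t)/t\big|\to0 .
\end{equation}
In particular, the limit points of $\xi_j(t)/t$ form an interval, contained in $(-1,1)$ by \eqref{eq:profile}. Let $c$ be one of them. The energy in $[\xi_j(t)-1,\xi_j(t)+1]$ is bounded below by some $e_*>0$. By \eqref{eq:tent} and \eqref{def:Theta},
\[
\Theta(c+\varepsilon)+\Theta(c-\varepsilon)-2\Theta(c)\geq e_*\varepsilon\quad\text{for }0<\varepsilon<1 .
\]
So $\Theta$ is not differentiable at $c$. A convex function has at most countably many such points, and the interval is reduced to one point $c_j$.

Define $y_j$ by interpolating $\xi_j$ linearly between large integers and mollifying. By \eqref{eq:incr}, $y_j-\xi_j\to0$ and $\dot y_j\to c_j$. Statement (2) of the theorem follows from \eqref{eq:profile}.

To prove (1), it suffices to show that any sequence $(t_i,x_i)$ with $t_i\to\infty$ has a subsequence along which the error tends to $0$. If $x_i-y_j(t_i)$ has a bounded subsequence for some $j$, this follows from (2). Otherwise, the distance from $x_i$ to $X(t_i)$ tends to infinity, and the limit in Proposition~\ref{pr:1} cannot be a moving kink. By Theorem~\ref{th:2} it is a vacuum. Along a subsequence, $x_i$ stays in the same gap between the groups, and the vacuum is the $\zeta_j$ attached to that gap. The sum of kinks in (1) has the same limit. This proves (1).

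\subsection{The radiation}\label{S:4.2}
Fix $j$ such that $I=(c_j,c_{j+1})$ is not empty. Set $m=m_{\zeta_j}$, $u=\phi-\zeta_j$, $N(u)=F(\zeta_j+u)-m^2u$ and $G(u)=\int_0^uN$. By \eqref{on:flat}, $N$, $N'$ and $G$ are $O(u^8)$. We write
\[
\nu=\frac xt,\qquad Bw=w_x+\nu w_t,\qquad\|w(t)\|_J^2=\int_{\nu\in J}\big(w_t^2+w_x^2+m^2w^2\big)\ud x .
\]
The energy of $\phi$ in $|x|>2t$ tends to zero, and so does that of any free wave. It is therefore enough to consider compact intervals $J\subset I$. For such $J$, statement (1) shows that $\sup_{\nu\in J}|u|\to0$, and $\|u(t)\|_J$ is bounded for large $t$.

\emph{Step 1. The nonlinear term.} We claim that, for every compact interval $J\subset I$,
\begin{equation}\label{eq:Str}
\lim_{T\to\infty}\int_T^{2T}\|u^7\|_{L^2(\nu\in J)}\ud t=0 .
\end{equation}
Solutions of $\Box v+m^2v=0$ satisfy $\|v\|_{L^6(\R^2)}\leq C\|(v,v_t)(0)\|_{H^{1/2}\times H^{-1/2}}$, see \cite{St}. By Sobolev embedding, $\|v\|_{L^6_tL^{12}_x}\leq C\|(v,v_t)(0)\|_{H^1\times L^2}$.

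Let $J'\subset I$ be a compact interval containing $J$ in its interior. Let $\cT$ be the domain of determinacy of $\{T\}\times TJ'$, restricted to $T\leq t\leq(1+\theta)T$. For small $\theta>0$, independent of $T$, it contains the part of $\{\nu\in J\}$ lying in this time interval, and $\sup_{\cT}|u|\to0$ as $T\to\infty$. By Duhamel's formula, the continuous function $A(\tau)=\|\mathbf 1_{\cT}u\|_{L^6([T,\tau];L^{12})}$ satisfies $A\leq C+o(1)A^6$. It is therefore bounded. Covering $[T,2T]$ by finitely many such intervals, we obtain \eqref{eq:Str}.

\emph{Step 2. A propagation estimate.} Let $w$ solve $\Box w+m^2w=f$. Let $e_0$, $q_0$, $\ell_0$ be the densities of \S\ref{S:2.1} for $w$ and the potential $\frac12m^2w^2$. For a smooth function $g=g(\nu)$, set
\[
\cJ_g[w]=\int\big(g\,e_0-g'\,(q_0+\nu e_0)\big)\ud x,\qquad X_g=(g-\nu g')\partial_t-g'\partial_x .
\]
The conservation laws with source and \eqref{eq:dir} give
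\begin{equation}\label{eq:virial}
\frac{\mathrm d}{\mathrm dt}\cJ_g[w]=\frac1t\int g''\big[(Bw)^2+(1-\nu^2)\ell_0\big]\ud x+\int f\,X_gw\ud x,
\end{equation}
where $\ell_0=\frac14\Box(w^2)-\frac12fw$. If $k\in\cC_c^\infty(\R)$ and $w$ has bounded energy in $\{\nu\in\supp k\}$, integration by parts gives
\begin{equation}\label{eq:IBP}
\int_T^{T'}\frac1t\int k(\nu)\,\Box(w^2)\ud x\ud t=O(T^{-1})\quad\text{uniformly in }T'\geq T .
\end{equation}

Identity \eqref{eq:virial} also holds for $\phi$, with the densities $e,q,\ell$ and with $f=0$. We take $g$ convex, with $g''\in\cC_c^\infty(I)$ and $g''=1$ on $J$. Then $g'$ and $g-\nu g'$ are bounded, and so is $\cJ_g[\phi]$. By \eqref{eq:ell}, \eqref{eq:Str} and \eqref{eq:IBP}, the term containing $\ell$ has a bounded time integral. Hence, for every compact interval $J\subset I$,
\begin{equation}\label{eq:prop}
\int_1^\infty\frac1t\int_{\nu\in J}(Bu)^2\ud x\ud t<\infty .
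\end{equation}

\emph{Step 3. Approximation by a free wave.} We claim that for every compact interval $J\subset I$ and every $\varepsilon>0$, there is a free wave $v$ such that
\begin{equation}\label{eq:approx}
\limsup_{t\to\infty}\|(u-v)(t)\|_J\leq\varepsilon .
\end{equation}
Choose nonnegative $g,g_1\in\cC_c^\infty(I)$ with $g=1$ near $J$ and $g_1=1$ near $\supp g$. By \eqref{eq:prop}, there is a sequence of times $T\to\infty$ along which
\[
\int_{|t-T|\leq1/m}\int_{\nu\in\supp g_1}(Bu)^2\to0 .
\]
Below, $o(1)$ refers to this sequence. Let $v$ be the free wave with the same data as $g_1(\nu)u$ at time $T$. Its energy is bounded independently of $T$.

Since $\|(\Box+m^2)(g_1u)\|_{L^2}\to0$ as $t\to\infty$, the energy of $v-g_1u$ is $o(1)$ for $|t-T|\leq1/m$. The norm of $Bv$ in $L^2(\{|t-T|\leq1/m\})$ is thus $o(1)$. The function $tBv=tv_x+xv_t$ solves the free equation, and \eqref{eq:mean} gives $\sup_t\|tBv\|_{L^2}=o(T)$. Together with \eqref{eq:prop}, this shows that $r=u-v$ satisfies
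\begin{equation}\label{eq:Br}
\int_T^\infty\frac1t\int_{\nu\in\supp g}(Br)^2\ud x\ud t=o(1).
\end{equation}
The data of $v$ at time $T$ are supported in $|x|\leq CT$, so that they are $O(\sqrt T)$ in $L^1$. For $t\geq2T$, the spatial frequencies below $\Lambda\geq1$ contribute $O(\Lambda^{3/2}(T/t)^{1/2})$ to $v(t)$, by van der Corput's lemma. The other frequencies contribute $O(\Lambda^{-1/2})$. With $\Lambda=(t/T)^{1/4}$, we get
\begin{equation}\label{eq:disp}
\|v(t)\|_{L^\infty}\leq C(T/t)^{1/8}\quad\text{for }t\geq T .
\end{equation}

We integrate \eqref{eq:virial} from the time $T$, for $w=r$ and $f=-N(u)$. Note that $\cJ_g[r](T)=0$. The first term contributes $o(1)$, by \eqref{eq:Br}, \eqref{eq:IBP} and \eqref{eq:Str}. For the second one, we write
\[
-N(u)X_gr=X_g\big(N(u)v-G(u)\big)-N'(u)\,v\,X_gu .
\]
The field $X_g$ has bounded coefficients and divergence $O(1/t)$. After integration by parts, the first term on the right contributes $o(1)$. By \eqref{eq:disp} and \eqref{eq:Str}, the last term contributes at most
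\[
C\sum_{k\geq0}2^{-k/8}\int_{2^kT}^{2^{k+1}T}\|u^7\|_{L^2(\nu\in\supp g)}\ud t=o(1).
\]
Therefore $\sup_{t\geq T}|\cJ_g[r](t)|=o(1)$.

Next, $q_0+\nu e_0=r_tBr-\nu\ell_0$. Fix a small $\theta>0$. By \eqref{eq:Br}, \eqref{eq:IBP} and \eqref{eq:Str} again, we deduce that
\[
\int_t^{(1+\theta)t}\frac1s\int g\,e_0\ud x\ud s=o(1)\quad\text{uniformly in }t\geq T .
\]
So $\int ge_0\ud x=o(1)$ at some time in $[t,(1+\theta)t]$. For small $\theta$, the backward light cone of $\{\nu\in J\}$ from time $(1+\theta)t$ down to time $t$ stays in the set where $g=1$. The local energy inequality and \eqref{eq:Str} give $\|r((1+\theta)t)\|_J=o(1)$, uniformly in $t\geq T$. This proves \eqref{eq:approx}.

\emph{Step 4. Conclusion.} In the Hilbert space of free waves, with the energy norm $\|\cdot\|$, let $\Pi_J$ be the orthogonal projection on the modes whose group velocity belongs to $J$. By stationary phase and density, $\|v(t)\|_J\to\|\Pi_Jv\|$ as $t\to\infty$, for every free wave $v$.

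Let $(J_k)$ be an increasing exhaustion of $I$ by compact intervals. Let $v^k$ satisfy \eqref{eq:approx} for $J_k$ and $\varepsilon=1/k$. The sequence $\Pi_{J_k}v^k$ is bounded by $\sqrt{2E}+1$, and $\|\Pi_{J_k}(v^l-v^k)\|\leq2/k$ for $l\geq k$. Any weak limit $v_j$ of this sequence satisfies $\|\Pi_{J_k}(v_j-v^k)\|\leq2/k$. Hence
\[
\limsup_{t\to\infty}\|(u-v_j)(t)\|_{J_k}\leq3/k\quad\text{for all }k .
\]
This is statement (3), and the proof of Theorem~\ref{th:1} is complete. \qed

\section{Applications}\label{S:5}

\subsection{Explicit potentials}\label{S:5.1}
Let $W_0$ be a smooth potential satisfying \eqref{on:W}, which is periodic or has finitely many vacua. Let $p\geq3$ be odd and let $V$ be given by \eqref{def:V}. Let $0<\kappa\leq1$ be such that the distance between any two vacua exceeds $4\kappa$. Define
\begin{equation}\label{def:Wk}
W_\kappa(\phi)=W_0(\phi)+\sum_{\zeta\in Z}\chi\Big(\frac{\phi-\zeta}\kappa\Big)\Big[\frac{m_\zeta^2}2(\phi-\zeta)^2+V(\phi-\zeta)-W_0(\phi)\Big].
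\end{equation}

\begin{theorem}[Modified models]\label{th:3}
The potential $W_\kappa$ is of class $\cC^p$ and has the same vacua and masses as $W_0$. It coincides with $W_0$ at distance at least $2\kappa$ from the vacua, and $\|W_\kappa-W_0\|_{\cC^2}\leq C\kappa$. The conclusions of Theorems~\ref{th:1} and~\ref{th:2} hold for $W_\kappa$.
\end{theorem}

\begin{proof}
The function $V$ is nonnegative, of class $\cC^p$, and vanishes for $u\leq0$. For $0<u<1$, only the terms with $n>1/u$ contribute to \eqref{def:V}. Thus $V$ and its derivatives of order at most $p+1$ vanish to infinite order at $0$. Near $\zeta$, $W_\kappa$ is a convex combination of $W_0$ and $\frac12m_\zeta^2u^2+V(u)$, where $u=\phi-\zeta$, and it equals the latter for $|u|\leq\kappa$. This gives \eqref{on:W} and \eqref{on:flat}. The bracket in \eqref{def:Wk} is $\cC^3$ and vanishes at $\zeta$ with its first two derivatives, which gives the $\cC^2$ bound.

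Finally, $V^{(p+2)}$ is a finite positive measure, with an atom at every rational point of $(0,1]$. Near $\zeta$, $W_\kappa^{(p+2)}$ is the sum of $\chi(u/\kappa)V^{(p+2)}$ and a bounded function. This proves \eqref{on:rough}.
\end{proof}

For $W_0=1-\cos\phi$, we obtain models arbitrarily $\cC^2$-close to the sine-Gordon equation in which no breather and no wobbling kink exists. For $W_0=(1-\phi^2)^2$ and small $\kappa$, the potential in the linearized operator $-\partial_x^2+W_\kappa''(H)$ is uniformly close to that of the $\phi^4$ kink. The internal mode persists, so that the criterion of \cite{KMMV} does not apply. If $W_0$ is equal to a fixed positive constant on a very long interval between two vacua, the linearized operator has a wide well, and the number of internal modes is as large as one wishes.

\subsection{Asymptotic stability of kinks}\label{S:5.2}

\begin{corollary}[Asymptotic stability]\label{co:1}
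Assume \eqref{on:W}, \eqref{on:flat} and \eqref{on:rough}. Every kink $H$ is asymptotically stable in the sense of \cite[Definition~1]{KMMV}. More precisely, if the data are close enough in $H^1\times L^2$ to those of a moving kink with profile $H$, then Theorem~\ref{th:1} holds with $n=1$ and $H_1=H$, in both time directions.
\end{corollary}

\begin{proof}
By orbital stability \cite[Theorem~1]{KMMV}, $(\phi,\phi_t)(t)$ stays close in $H^1\times L^2$ to a translate of the initial moving kink, for all $t\in\R$. In particular, $\phi(t)$ is uniformly close to this translate. This is compatible with statement (1) of Theorem~\ref{th:1} only if $n=1$ and $H_1$ is a translate of $H$. Negative times follow by time reversal.
\end{proof}

For a double-well potential, the basin of attraction contains an explicit large set.

\begin{corollary}[Double-well models]\label{co:2}
Assume \eqref{on:W}, \eqref{on:flat} and \eqref{on:rough}, and that there are exactly two vacua. Let $E_H$ be the energy of the static kink, and let $\phi$ be a solution of energy $E$.
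\begin{enumerate}
\item If $\phi(t,-\infty)\neq\phi(t,+\infty)$ and $E<3E_H$, then Theorem~\ref{th:1} holds with $n=1$.
\item If $\phi(t,\pm\infty)=\zeta$ and $E<2E_H$, then $\phi-\zeta$ scatters to a free wave in $H^1\times L^2$.
\end{enumerate}
\end{corollary}

\begin{proof}
Statements (1) and (2) of Theorem~\ref{th:1} give $E\geq\sum_j\gamma_jE_H\geq nE_H$. The number $n$ is odd in the first case and even in the second. When $n=0$, statement (3) applies with $J=\R$.
\end{proof}

\end{document}
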